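\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6in,9in}]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\db}{{\mathchar'26\mkern-12mu\mathrm d}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bN}{\mathbf N}
\newcommand{\bB}{\mathbb B}
\newcommand{\bH}{\mathbb H}
\newcommand{\bW}{\mathbb W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\Nex}{\mathcal N_{\rm ex}}
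\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\tn}[1]{{|\!|\!|#1|\!|\!|}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\labelenumi}{\roman{enumi})}

\title{The Huang--Yang formula for a two-dimensional Fermi gas:\\ lower bound and the next order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the ground state energy density of a dilute, repulsive, two-dimensional Fermi gas through third order in $|\ln(\varrho a^2)|^{-1}$, by matching upper and lower bounds. This proves the two-dimensional Huang--Yang formula, whose upper bound is due to Hainzl, Saxler and Seiringer, and identifies the term that follows it. The Huang--Yang coefficient is computed in closed form. Hard discs and all spin polarizations are included, and the Huang--Yang formula holds for every non-negative radial potential with a finite scattering length.
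\end{abstract}

\tableofcontents

\section{Introduction and main result}

We study $N=N_\up+N_\dn$ fermions of spin $\frac12$ in $[-L/2,L/2]^2$, with Dirichlet boundary conditions and Hamiltonian
\begin{equation}
H=-\sum_{i=1}^N\Delta_{x_i}+\sum_{i<j}V(x_i-x_j),
\end{equation}
understood as a quadratic form. Wave functions are antisymmetric in the positions of each spin component separately. We write $e(\varrho_\up,\varrho_\dn)$ for any limit point of the ground state energy divided by $L^2$, as $L\to\infty$ with $N_\sigma/L^2\to\varrho_\sigma$. If $V$ decays like $|x|^{-2-\epsilon}$, the limit exists and does not depend on the boundary conditions \cite{Rob}; we shall not use this.

\begin{assumption}\label{ass}
The potential $V:\mathbb R^2\to[0,\infty]$ is measurable, radial and not almost everywhere zero, and $\int_{|x|>R_0}V(x)\ln^2(|x|/R_0)\,\dd x<\infty$ for some $R_0>0$.
\end{assumption}

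For large $r$ define $a_r$ by
\begin{equation}\label{scat}
\frac{4\pi}{\ln(r/a_r)}=\min\Big\{\int_{|x|<r}\big(2|\nabla f|^2+V|f|^2\big)\ :\ f=1\text{ for }|x|=r\Big\}.
\end{equation}
Then $a_r$ increases to the scattering length $a$, and the integral condition in Assumption~\ref{ass} is equivalent to $a<\infty$ \cite{LY,LS}. With $\varrho=\varrho_\up+\varrho_\dn$, put
\begin{equation}
\delta=\frac1{|\ln(\varrho a^2)|},\qquad
t=\frac{\min_\sigma\varrho_\sigma}{\max_\sigma\varrho_\sigma},\qquad
\tau=\int_{|x|>a(\varrho a^2)^{-1/4}}V(x)\ln^2(|x|/a)\,\dd x .
\end{equation}

The third-order coefficient is given by the following integrals. Let $\db k=\dd k/(2\pi)^2$, let $B_\sigma$ be the centered disc of radius $k_\sigma=(4\pi\varrho_\sigma)^{1/2}$, and let $\kappa=2\ee^{-\gamma}\varrho^{1/2}$, where $\gamma$ is Euler's constant. For momenta with $k+k'=p+p'$ set
\begin{equation}
D=p^2+p'^2-k^2-k'^2,\qquad \cD=\frac{\one(|k|\le k_\up<|p|)\,\one(|k'|\le k_\dn<|p'|)}{D}.
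\end{equation}
Whenever three of these momenta are displayed, the fourth is fixed by $k+k'=p+p'$. For $(k,k')\in B_\up\times B_\dn$ let
\begin{equation}
I(k,k')=\int\Big(\cD-\frac{\one(|p|>\kappa)}{2p^2}\Big)\db p ,
\end{equation}
and define
\begin{equation}\label{Y}
\begin{aligned}
Y_1&=\int_{B_\up\times B_\dn} I^2\,\db k\,\db k', &
Y_2&=\int\Big(\int\cD\,\db k\Big)^2\db p\,\db p',\\
Y_3&=\int\Big(\int\cD\,\db k\Big)^2\db k'\,\db p, &
Y_4&=\int\Big(\int\cD\,\db k'\Big)^2\db k\,\db p'.
\end{aligned}
\end{equation}
By scaling and spin symmetry,
\begin{equation}\label{G}
G(t)=(8\pi)^3\varrho^{-2}\,(Y_1+Y_2-Y_3-Y_4)
\end{equation}
depends only on $t$.

\begin{theorem}\label{main}
There is a universal constant $C$ with the following property. If $V$ satisfies Assumption~\ref{ass} and $\varrho$ is small enough, depending only on $V$, then
\begin{equation}\label{maineq}
e(\varrho_\up,\varrho_\dn)=2\pi(\varrho_\up^2+\varrho_\dn^2)+8\pi\delta\,\varrho_\up\varrho_\dn+16\pi\delta^2F(t)\,\varrho_\up\varrho_\dn+\delta^3G(t)\,\varrho^2+\mathcal R
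\end{equation}
with $|\mathcal R|\le C\varrho^2\big(\delta^4|\ln\delta|^C+\delta^2\tau\big)$ and
\begin{equation}\label{F}
F(t)=\gamma+\frac12+\frac t4+\frac12\ln\frac{\pi}{4(1+t)} .
\end{equation}
The function $G$ is bounded on $[0,1]$, and $G(1)>0$.
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item The first two terms of \eqref{maineq} were established by Lieb, Seiringer and Solovej \cite{LSS}. For $V$ decaying like $|x|^{-2-\epsilon}$, Hainzl, Saxler and Seiringer \cite{HSS} proved that the first three terms are an upper bound, up to $C\varrho^2\delta^3|\ln\delta|^2$, and conjectured the matching lower bound. For such $V$, hard discs included, $\tau$ is bounded by a positive power of $\varrho a^2$. Theorem~\ref{main} thus proves their conjecture, with error $O(\varrho^2\delta^3)$. Since $G(1)>0$, this order is optimal.
\item Assumption~\ref{ass} implies $\tau\to0$ as $\varrho\to0$. The three-term formula therefore holds with error $o(\varrho^2\delta^2)$ whenever the scattering length is finite.
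\item In \cite{HSS} the function $F$ is given by a six-dimensional integral. It equals $-4\pi$ times the mean of $I$ over $B_\up\times B_\dn$, and Lemma~\ref{lem:F} evaluates it.
\item For $\varrho_\up=\varrho_\dn$, the second-order term was computed by formal perturbation theory in \cite{Blo,ERZ}, and the third-order term in \cite{Kai1,Kai2,BBFM}. The polarized gas was studied numerically at second order in \cite{Con}.
\item In three dimensions the Huang--Yang formula was proved in \cite{GHNS1,GHNS2} for compactly supported $V\in L^2$; see also \cite{CWZ}.
\item We do not claim that the logarithm in the bound on $\mathcal R$ is optimal. That bound is uniform in $t$, but it is proportional to $\varrho^2$ rather than to $\varrho_\up\varrho_\dn$.
\end{enumerate}
\end{remarks}

\subsection{Strategy of the proof}

In Section~\ref{s1} we pass to a torus containing at most $\delta^{-C}$ particles. In Section~\ref{s2} we bound its energy from above and below by that of two soft Hamiltonians. The upper bound uses a Jastrow factor, as in \cite{FGJMO,HSS}. The lower bound uses a sharp version of the Dyson inequality with momentum cutoff of \cite{LSS}. Both are normally spoiled by three-body terms. We avoid these altogether: among any three particles two have equal spin, and Widman's hole-filling argument \cite{Wid} shows that such particles can be kept apart at negligible cost.

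In Section~\ref{s3} we conjugate the soft Hamiltonians with the unitary operator used for the trial state in \cite{GHNS1,HSS}, but we estimate the result on \emph{all} states. The main point is Lemma~\ref{lem:pair}: on states of low energy, a product of two annihilation operators acts like an explicit, small product of two creation operators. This gives both bounds through third order. The coefficients are evaluated in Section~\ref{s4}, and Section~\ref{s5} completes the proof.

By scaling we set $\varrho=1$, so that $a=\ee^{-1/(2\delta)}$. We use parameters
\begin{equation}\label{par}
K=\delta^{-5}\ \ll\ \eta^{-1}\ \ll\ \ell\ \ll\ R^{-1}\ \ll\ b^{-1}\ \ll\ \Lambda,
\end{equation}
each a fixed power of the preceding one. The proof produces finitely many errors of the form $X^CY^{-c}$, where $Y$ comes after $X$ in \eqref{par} and the exponents $C,c>0$ are absolute. We choose the powers successively so large that all these errors are $O(\delta^5)$, and call them \emph{negligible}. The length $r_0=a^{1/2}$ is smaller than any power of $\delta$. We write $X\lesssim Y$ for $X\le C|\ln\delta|^CY$, and $X=\tO(Y)$ for $|X|\lesssim Y$.

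\section{Step 1. Reduction to smaller boxes}\label{s1}

Split $V=V_0+V_1$ with $V_0=V\one(|x|\le r_0)$, and put $a_0=a_{r_0}$ and $\delta_0=|\ln a_0^2|^{-1}$. Let $f_0\ge0$ be the minimizer in \eqref{scat} for $V_0$, normalized and extended so that $f_0(x)=\ln(|x|/a_0)$ for $|x|\ge r_0$. It is radial and increasing \cite{LY}.

\begin{lemma}\label{lem:tail}
We have $\|V_1\|_1\le16\delta^2\tau$ and $|\delta-\delta_0|\le C\delta^2\tau$.
\end{lemma}

\begin{proof}
The first bound follows from $\ln(r_0/a)=1/(4\delta)$. For the second, insert $f_0/\ln(r/a_0)$ in \eqref{scat}. After rearranging,
\[
0\le 4\pi\ln\frac{a_r}{a_0}\le\frac{\ln(r/a_r)}{\ln(r/a_0)}\int V_1\ln^2\frac{|x|}{a_0}\le4\tau,
\]
since $a_0\ge a/2$ and $r_0\ge2a$ at low density. Now let $r\to\infty$.
\end{proof}

Let $E_V(\bN)$ be the ground state energy of $\bN=(N_\up,N_\dn)$ particles on the torus of side $\ell$, interacting through the periodization of $V$. The next lemma is a standard localization, cf.\ \cite{Rob}.

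\begin{lemma}\label{lem:box}
For $\mu=(\mu_\up,\mu_\dn)\in[0,C]^2$,
\begin{equation}\label{boxlow}
e(\varrho_\up,\varrho_\dn)-\sum_\sigma\mu_\sigma\varrho_\sigma\ge\ell^{-2}\min_{\bN}\big(E_{V_0}(\bN)-\mu\cdot\bN\big)-C\ell^{-1/2}.
\end{equation}
If $N_\sigma/\ell^2=\varrho_\sigma+\ell^{-1/3}+O(\ell^{-1})$ for both spins, then
\begin{equation}\label{boxup}
e(\varrho_\up,\varrho_\dn)\le\ell^{-2}E_V(\bN)+C\ell^{-1}+C\|V_1\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
For $\ell/2\le d\le\ell$ choose a Lipschitz function $h_d\ge0$, supported in a square of side $d+\ell^{1/2}$, with $\sum_{z\in d\mathbb Z^2}h_d(x+z)^2=1$ and $|\nabla h_d|^2\le C/\ell$.

For \eqref{boxlow} take $d=\ell-\ell^{1/2}-1$. Given a normalized $\Psi$ in the large box, let $\Psi_z=\Psi\prod_ih_d(x_i+z_i)$ for $z\in(d\mathbb Z^2)^N$. By the IMS formula, the energies of the $\Psi_z$ add up to that of $\Psi$ plus at most $CN/\ell$. In $\Psi_z$, group the particles according to the value of $z_i$, and discard $V_1$ and all interactions between groups. Each group has the correct antisymmetry and lies in a square of side $\ell-1$, which embeds in the torus. So each of the $(L/d)^2(1+o(1))$ possible groups contributes at least the minimum in \eqref{boxlow}. This minimum lies in $[-C\ell^2,0]$, and \eqref{boxlow} follows.

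For \eqref{boxup}, let $\Psi$ be a periodic ground state. The function $\Psi\prod_ih_\ell(x_i)$ on $\mathbb R^{2N}$ is normalized and has energy at most $E_V(\bN)+CN/\ell$, because $V$ is bounded by its periodization. Fill the large box with copies of it at spacing $\ell+\ell^{1/2}+1$, and antisymmetrize. In each copy, first translate $\Psi$ by an independent, uniformly random vector. The averaged one-particle density is then bounded by $C$, so the mean interaction between copies is at most $C\|V_1\|_1$ per unit area. The resulting densities exceed $\varrho_\sigma$, and tracing out surplus particles does not raise the energy.
\end{proof}

\section{Step 2. Reduction to a soft interaction}\label{s2}

\subsection{The soft Hamiltonians}

Momenta now range over $(2\pi/\ell)\mathbb Z^2$. Consider the fermionic Fock space over the modes $|k|\le\Lambda$, with annihilation operators $\hat a_{k,\sigma}$ and particle numbers $\cN=(\cN_\up,\cN_\dn)$. Put
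\[
a_\sigma(x)=\frac1\ell\sum_{|k|\le\Lambda}\ee^{\ii k\cdot x}\hat a_{k,\sigma},\qquad A_z(x)=a_\dn(x-z/2)\,a_\up(x+z/2).
\]
For probability measures $\nu,m$ on $\mathbb R^2$ and $g>0$, let
\begin{equation}\label{soft}
\cH=\sum_{\sigma,\,|k|\le\Lambda}k^2\hat a^*_{k,\sigma}\hat a_{k,\sigma}+\bW,\qquad
\bW=g\iiint A_z(x+y)^*A_z(x)\,\dd x\,m(\dd y)\,\nu(\dd z).
\end{equation}
The matrix element of $\bW$ for $(k{\up},k'{\dn})\to(p{\up},p'{\dn})$ is $g\ell^{-2}v$, where $v=\hat m(k+k')\hat\nu(p-k)$. We need two choices:
\begin{equation}\label{pm}
\begin{aligned}
\cH^+:&\quad\hat\nu(p)=J_0(b|p|),&&\hat m=1,&&g=4\pi/\ln(b/a_0),\\
\cH^-:&\quad\hat\nu=1,&&\hat m(P)=\ee^{-b^2P^2},&&g=4\pi/\ln\big(2\ee^{-\gamma}/(a_0\Lambda)\big).
\end{aligned}
\end{equation}
In the first, $\nu$ is the uniform measure on the circle of radius $b$. In both, $g=8\pi\delta_0+\tO(\delta^2)$.

\begin{proposition}\label{prop:up}
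Let $\psi$ be a normalized vector with particle numbers $\bN$, where $N\le C\ell^2$. Suppose that $\langle\psi,\cH^+\psi\rangle\le C\ell^2$ and
\begin{equation}\label{pairdens}
\int\|a_{\sigma'}(x)a_\sigma(x+z)\psi\|^2\,\dd x\le C\ell^2\quad\text{for all }z,\sigma,\sigma'.
\end{equation}
Then $E_V(\bN)\le\langle\psi,\cH^+\psi\rangle+C\ell^2(\delta^4+\|V_1\|_1)$.
\end{proposition}

\begin{proposition}\label{prop:low}
For $\mu\in[0,C]^2$ and all $\bN$,
\[
E_{V_0}(\bN)-\mu\cdot\bN\ge\inf\operatorname{spec}(\cH^--\mu\cdot\cN)-C\ell^2\delta^4.
\]
\end{proposition}

In the proofs we may assume that $V$ is bounded and compactly supported. Indeed, the constants will not depend on $\sup V$ or on the support. If $V$ is approximated by $\min\{V,n\}\one(|x|\le n)$, then $a_0$, $E_V$ and $E_{V_0}$ converge, by Rellich's theorem and monotone convergence. For bounded $V$ we have $2\Delta f_0=V_0f_0$.

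\subsection{Separation of equal spins}

\begin{lemma}\label{lem:sep}
Consider $N\le C\ell^2$ fermions on the torus with non-negative pair interactions. These may depend on the spins, and may consist of bounded functions and multiples of the uniform measure on a circle. Suppose that the ground state energy is $E\le C\ell^2$. Then there is a normalized state with energy at most $E+\delta^4$ that vanishes whenever two particles of equal spin are closer than $R$.
\end{lemma}

\begin{proof}
Let $\Psi$ be a normalized ground state and $Q$ the energy form. Since $\Psi$ is also an eigenfunction on the space without symmetry constraints, every real Lipschitz function $\zeta$ satisfies
\begin{equation}\label{ims}
\|\nabla(\zeta\Psi)\|^2\le Q(\zeta\Psi)=E\|\zeta\Psi\|^2+\|\Psi\nabla\zeta\|^2 .
\end{equation}
Fix two particles of equal spin with relative coordinate $z$, and let $\cI(r)=\int_{|z|<r}|\nabla\Psi|^2$, where $\nabla$ is the gradient in all variables. As $\Psi$ is odd in $z$, the Poincar\'e inequality on circles gives
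\begin{equation}\label{hardy}
\int_{r_1<|z|<r_2}\frac{|\Psi|^2}{|z|^2}\le \cI(r_2)-\cI(r_1).
\end{equation}
In \eqref{ims} take $\zeta=\zeta(|z|)$ equal to $1$ for $|z|\le r$, equal to $0$ for $|z|\ge2r$, and linear in between. Then
\[
\cI(r)\le4Er^2\,\cI(2r)+8\big(\cI(2r)-\cI(r)\big).
\]
For $r\le c/\ell$ we have $4Er^2\le\frac12$, hence $\cI(r)\le\frac{17}{18}\cI(2r)$. Iterating, and using $\cI\le E$, we get $\cI(2R)\le C\ell^2(\ell R)^\alpha$ with an absolute $\alpha>0$.

Now let $\zeta$ be the product, over all pairs of equal spin, of the cutoff that rises linearly from $0$ at distance $R$ to $1$ at distance $2R$. By \eqref{hardy}, both $1-\|\zeta\Psi\|^2$ and $\|\Psi\nabla\zeta\|^2$ are at most $\ell^CR^\alpha$. By \eqref{ims}, $\zeta\Psi/\|\zeta\Psi\|$ is the desired state.
\end{proof}

In the rest of this section, $x_i$ and $y_j$ denote the positions of the particles of spin $\up$ and $\dn$.

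\subsection{The Jastrow factor}

\begin{proof}[Proof of Proposition~\ref{prop:up}]
Let $g,\nu$ be as for $\cH^+$. Consider the Hamiltonian in which opposite spins interact through $g\nu+V_1$ and equal spins through $V_1$. By \eqref{pairdens}, its expectation in $\psi$ is at most $E':=\langle\psi,\cH^+\psi\rangle+C\ell^2\|V_1\|_1$. Lemma~\ref{lem:sep} gives a state $\Psi$ of energy at most $E'+\delta^4$ in which equal spins are $R$-separated.

Let $f=f_0/\ln(b/a_0)$ for $|x|\le b$ and $f=1$ otherwise. Then $0\le f\le1$ and $-2\Delta f+V_0f=g\nu$. Put $\Theta=\prod_{i,j}f(x_i-y_j)$. Since $2b<R$, on the support of $\Psi$ no particle is within distance $b$ of two others. Thus no three-body term arises there, and
\[
\Big(-\Delta+\sum_{i,j}V_0(x_i-y_j)\Big)\Theta=\sum_{i,j}g\nu(x_i-y_j)\,\Theta .
\]
Moreover, $V_0$ does not act between equal spins, as $r_0<R$. An integration by parts shows that the energy of $\Theta\Psi$ for the potential $V$ is
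\[
\int\Theta^2\Big(|\nabla\Psi|^2+\sum_{i,j}g\nu(x_i-y_j)|\Psi|^2+\sum_{\rm pairs}V_1|\Psi|^2\Big)\le E'+\delta^4 .
\]
Finally, the embedding $H^1\subset L^4$ in one variable gives
\[
1-\|\Theta\Psi\|^2\le\sum_{i,j}\int_{|x_i-y_j|<b}|\Psi|^2\le CN^2b\,\|\Psi\|_{H^1}^2\le\ell^Cb ,
\]
so the normalization causes a negligible error.
\end{proof}

\subsection{A Dyson inequality with sharp cutoff}

Let $\Pi$ be the projection onto momenta $|p|\le\Lambda$, and $\Pi^\perp=1-\Pi$. The function $s=V_0f_0/(4\pi)$ is a radial probability density supported in $|x|\le r_0$. By Newton's theorem, $f_0=s*\ln(|\cdot|/a_0)$. We shall use the classical asymptotics
\begin{equation}\label{bessel}
\int_x^\infty J_0(p)^j\,\frac{\dd p}p=\ln\frac{2\ee^{-\gamma}}x+O(x^2)\qquad(j=1,2,\quad x\to0),
\end{equation}
which follow from \cite[(9.1.12), (11.1.20), (11.4.43)]{AS}.

\begin{lemma}\label{lem:dyson}
Let $y_1,\dots,y_n$, with $n\le C\ell^2$, be points of the torus at mutual distances at least $R$. Let $g$ be as for $\cH^-$. Then for all $u\in H^1$,
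\[
\|\nabla\Pi^\perp u\|^2+\frac12\sum_j\int V_0(x-y_j)|u(x)|^2\,\dd x\ge\frac{g}{2(1+\theta)}\sum_j|(s*\Pi u)(y_j)|^2,\qquad\theta=\frac{C\ell^2}{\Lambda R}.
\]
\end{lemma}

\begin{proof}
For $c\in\mathbb C^n$ put $s_c=\sum_jc_js(\cdot-y_j)$. Completing squares gives
\begin{align*}
\frac12\sum_j\int V_0(x-y_j)|u|^2&\ge4\pi\Re\langle s_c,u\rangle-2\pi|c|^2\int sf_0,\\
\|\nabla\Pi^\perp u\|^2&\ge-4\pi\Re\langle s_c,\Pi^\perp u\rangle-(2\pi)^2\langle s_c,\Pi^\perp(-\Delta)^{-1}s_c\rangle .
\end{align*}
The right sides add up to $4\pi\Re\langle s_c,\Pi u\rangle-\langle c,Mc\rangle$, where
\[
M_{ij}=2\pi\delta_{ij}\int sf_0+\Big(\frac{2\pi}\ell\Big)^2\sum_p\phi(p)\,\ee^{\ii p\cdot(y_i-y_j)},\qquad\phi(p)=\one(|p|>\Lambda)\frac{\hat s(p)^2}{p^2}.
\]
Since $\hat s$ is an average of $J_0(r|p|)$ over $r\le r_0$, we have $|\hat s|\le1$ and $|\nabla\hat s(p)|\le C(r_0/|p|)^{1/2}$. Therefore
\[
\ell^{-2}\sum_p\ \sup_{|q-p|\le2\pi/\ell}|\phi(q)-\phi(p)|\le\frac C{\ell\Lambda},
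\]
including the contribution of the jump at $|p|=\Lambda$.

For $i\ne j$, sum by parts in a direction in which $y_i-y_j$ has a component of size at least $R/2$ modulo $\ell$. This gives $|M_{ij}|\le C/(\Lambda R)$. For $i=j$ we may replace the sum by $\int\phi$, with an error $C/(\ell\Lambda)$. By \eqref{bessel},
\[
2\pi\int sf_0+\int\phi=2\pi\iint s(x)s(y)\Big(\ln\frac{|x-y|}{a_0}+\int_\Lambda^\infty J_0(p|x-y|)\frac{\dd p}p\Big)\dd x\,\dd y=\frac{8\pi^2}g+O(\Lambda^2r_0^2).
\]
Hence $M\le8\pi^2(1+\theta)/g$. Optimizing over $c$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:low}]
The right side is negative, so we may assume that $E:=E_{V_0}(\bN)<\mu\cdot\bN$. The Pauli principle then forces $N\le C\ell^2$ and $E\le C\ell^2$. Take $\Psi$ from Lemma~\ref{lem:sep} and drop the interaction between equal spins. Apply Lemma~\ref{lem:dyson} to each particle, with the particles of opposite spin as the fixed points. If $T_<$ is the kinetic energy of the modes $|k|\le\Lambda$, we obtain
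\begin{equation}\label{afterdyson}
(1+\theta)(E+\delta^4)\ge\langle\Psi,T_<\Psi\rangle+\frac g2\sum_{i,j}\sum_P\big(\|\Gamma^\up_{ij}(P)\|^2+\|\Gamma^\dn_{ij}(P)\|^2\big).
\end{equation}
Here
\[
\Gamma^\up_{ij}(P)=\frac1\ell\sum_{p+p'=P}\hat s(p)\one(|p|\le\Lambda)\,\hat\Psi(p,p'),
\]
where $\hat\Psi(p,p')$ are the coefficients of $\Psi$ in the orthonormal plane waves in $(x_i,y_j)$. The vector $\Gamma_{ij}^\dn$ is defined with $p$ and $p'$ exchanged in the multiplier. Let $\Gamma_{ij}$ be the same expression with the multiplier $\one(|p|,|p'|\le\Lambda)$. Then $\langle\Psi,\bW\Psi\rangle=g\sum_{i,j,P}\hat m(P)\|\Gamma_{ij}(P)\|^2$.

To compare the two, note that $|\hat s(p)-1|\le\Lambda r_0$ for $|p|\le\Lambda$, and that
\[
\frac1{\ell^2}\sum_{|p|\le\Lambda}\frac1{1+p^2}\lesssim1,\qquad
\frac{\hat m(P)}{\ell^2}\sum_{|p|\le\Lambda<|P-p|}\frac1{1+p^2}\lesssim\hat m(P)\frac{1+|P|}\Lambda\lesssim\frac1{b\Lambda}.
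\]
Since $\|\Psi\|_{H^1}^2\le C\ell^2$, the Cauchy--Schwarz inequality yields
\[
\sum_P\|\Gamma_{ij}(P)\|^2\lesssim\ell^2,\qquad\sum_P\hat m(P)\|\Gamma^\sigma_{ij}(P)-\Gamma_{ij}(P)\|^2\lesssim\frac{\ell^2}{b\Lambda}.
\]
As $0\le\hat m\le1$, the right side of \eqref{afterdyson} is at least $\langle\Psi,\cH^-\Psi\rangle-\ell^C(b\Lambda)^{-1/2}$. Here $\cH^-$ acts as the identity on the modes $|k|>\Lambda$. The expected number of particles in these modes is at most $C\ell^2/\Lambda^2$, so $\mu\cdot\bN$ may be replaced by $\langle\Psi,\mu\cdot\cN\Psi\rangle$. All these errors, and $\theta E$, are negligible.
\end{proof}

\section{Step 3. Upper and lower bounds for a soft interaction}\label{s3}

In this section $\cH$ is either of the operators $\cH^\pm$.

\subsection{Notation}

Let $\bar k_\sigma^2=4\pi(\varrho_\sigma+\ell^{-1/3})$. Let $\Omega$ be the Slater determinant filling the modes $|k|\le\bar k_\sigma$. Its densities are $n_\sigma=\varrho_\sigma+\ell^{-1/3}+O(\ell^{-1})$. Put $\mu_\up=\bar k_\up^2+gn_\dn$ and $\mu_\dn=\bar k_\dn^2+gn_\up$.

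Write $a_\up(x)=c_1(x)+c_3(x)^*$ and $a_\dn(x)=c_2(x)+c_4(x)^*$, where $c_1,c_2$ contain the modes $|k|>\bar k_\sigma$. Thus $c_1,c_2$ annihilate particles, $c_3,c_4$ annihilate holes, and $c_\alpha\Omega=0$. We call $\alpha$ the \emph{species}. Fields of different species anticommute, also with each other's adjoints.

Let $\Nex$ be the number of particles plus holes. Let $\bH_0$ be the free Hamiltonian in which a particle or hole of momentum $k$ and spin $\sigma$ has energy $\omega=|k^2-\bar k_\sigma^2|+\eta$. Since $\ell^{-1}\le\eta$, counting lattice points in annuli gives
\begin{equation}\label{dos}
\#\{k:\omega\le E\}\le C\ell^2E\qquad\text{for all }E>0.
\end{equation}
Hence $\Nex\le C\ell^2E+\bH_0/E$ for all $E>0$.

Wick ordering with respect to $\Omega$ gives
\begin{equation}\label{wick}
\cH-\mu\cdot\cN=\langle\Omega,(\cH-\mu\cdot\cN)\Omega\rangle+\bH_0+\sum_{j=0}^4\bW_j+\mathcal E,\qquad\pm\mathcal E\le C\eta(\bH_0+\ell^2).
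\end{equation}
Here $\bW_j=\bW_{4-j}^*$ collects the normal-ordered quartic terms with $j$ annihilation operators. The error $\mathcal E$ consists of $-\eta\Nex$ and of the difference between the Hartree potential $g\ell^{-2}\sum_{|k'|\le\bar k_{\sigma'}}\hat m(k+k')$ and $gn_{\sigma'}$, for $\sigma'\neq\sigma$. This difference is $O(b^2(1+k^2))$.

In \eqref{soft}, each field is evaluated at $x$ plus a shift, and the shifts are averaged with a probability measure. All estimates below are uniform in the shifts, so we suppress the shifts and their average. With this convention,
\[
\bW_4=\pm g\int c_1(x)c_2(x)c_3(x)c_4(x)\,\dd x .
\]
For $t\ge0$ let $c_\alpha^t$ be $c_\alpha$ with each mode multiplied by $\ee^{-t\omega}$, and let $\bW_4^t$ be $\bW_4$ with every $c_\alpha$ replaced by $c_\alpha^t$. Following \cite{GHNS1,HSS}, define
\begin{equation}
\bB=\int_0^\infty\bW_4^t\,\dd t,\qquad S=\bB-\bB^*,\qquad\text{so that}\qquad[\bH_0,S]=-\bW_4-\bW_0 .
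\end{equation}

\subsection{Main result for soft potentials}

Set
\[
e_1=\ell^{-2}\langle\Omega,\cH\Omega\rangle,\qquad e_2=-\ell^{-2}\langle\Omega,\bW_4\bB^*\Omega\rangle,\qquad e_3=\ell^{-2}\langle\bB^*\Omega,\bW_2\bB^*\Omega\rangle .
\]

\begin{theorem}\label{thm:soft}
We have
\[
\ell^{-2}\inf\operatorname{spec}(\cH-\mu\cdot\cN)=e_1+e_2+e_3-\mu\cdot n+\tO(\delta^4).
\]
The state $\psi=\ee^S\Omega$ has particle numbers $n_\sigma\ell^2$, satisfies \eqref{pairdens}, and
\[
\ell^{-2}\langle\psi,\cH\psi\rangle=e_1+e_2+e_3+\tO(\delta^4).
\]
\end{theorem}

For the proof, fix an arbitrary normalized vector $\psi$ and let $\psi_s=\ee^{(s-1)S}\psi$ for $0\le s\le1$. For an operator $A$ and an operator-valued function $X(x)$, write
\[
\langle A\rangle_s=\ell^{-2}\langle\psi_s,A\psi_s\rangle,\qquad\tn X_s^2=\ell^{-2}\int\|X(x)\psi_s\|^2\,\dd x .
\]
Then $\partial_s\langle A\rangle_s=\langle[A,S]\rangle_s$. All errors will be expressed in terms of
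\begin{equation}
\eps=\langle\bH_0\rangle_0^{1/2}+\delta^2 .
\end{equation}
We shall often use that $\delta\le\eps^{1/2}$.

\subsection{Bounds on the fields and $t$-integrals}

Let $w_\alpha(t)=\|c_\alpha^t(x)\|=(\ell^{-2}\sum_k\ee^{-2t\omega})^{1/2}$, with the sum over the modes of species $\alpha$. By \eqref{dos}, $w_\alpha(t)^2\le C\ee^{-\eta t}\min\{\Lambda^2,t^{-1}\}$. For holes we also have $w_\alpha\le C$. At most two species are not holes, so
\begin{equation}\label{tint}
\int_0^\infty\prod_{\alpha\in\Sigma}w_\alpha(t)\,\dd t\lesssim1\qquad\text{for every }\Sigma\subset\{1,2,3,4\}\text{ with }|\Sigma|\ge2 .
\end{equation}
The contraction $C^t_\alpha(x-y)=\{c_\alpha^t(x),c_\alpha(y)^*\}$ satisfies
\begin{equation}\label{contr}
\|C_\alpha^t\|_2=w_\alpha(t),\qquad\|C_\alpha^{t+t'}\|_\infty\le w_\alpha(t)w_\alpha(t'),\qquad\|C_\alpha^t*\phi\|_2\le\|\phi\|_2,
\end{equation}
the last bound also for vector-valued $\phi$. In particular $\|C_\alpha^tC_\beta^t\|_1\le w_\alpha(t) w_\beta(t)$.

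\begin{lemma}\label{lem:fields}
For all species $\alpha,\beta$ and all $t\ge0$,
\[
\tn{c_\alpha^t}_s^2\le\langle\Nex\rangle_s\le C\langle\bH_0\rangle_s^{1/2},\qquad
\tn{c_\alpha^tc_\beta^t}_s\lesssim\langle\bH_0\rangle_s^{1/2},\qquad
\|[c_\alpha^t(x),\bB^*]\|\lesssim\delta .
\]
\end{lemma}

\begin{proof}
The first bound follows from Parseval's identity and $\Nex\le C\ell^2E+\bH_0/E$.

For the second, split each field into $O(|\ln\delta|)$ shells $E\le\omega<2E$. By \eqref{dos}, the field of such a shell has operator norm at most $CE^{1/2}$. Its $\tn\cdot_s$-norm is at most $(\langle\bH_0\rangle_s/E)^{1/2}$. In each product of two shells, anticommute so that the higher shell acts first. The product is then bounded by $C\langle\bH_0\rangle_s^{1/2}$.

For the third, $[c_\alpha^t(x),\bB^*]=\pm g\int_0^\infty T_{t'}^*\,\dd t'$, where
\[
T_{t'}=\int\phi(y)\prod_{\beta\ne\alpha}c_\beta^{t'}(y)\,\dd y,\qquad\|\phi\|_2=w_\alpha(t+t')\le w_\alpha(t').
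\]
As in \cite{CHN,GHNS2}, we use $T^*T\le\{T,T^*\}$. Since $T$ is odd, the term without contractions cancels in the anticommutator. Let $\beta_1,\beta_2,\beta_3$ be the three species in any order, and abbreviate $w_\beta=w_\beta(t')$. By \eqref{contr}, the terms with one, two and three contractions have norms at most $\|\phi\|_2^2$ times
\[
w_{\beta_2}^2w_{\beta_3}^2,\qquad w_{\beta_1}w_{\beta_2}w_{\beta_3}^2,\qquad w_{\beta_1}^2w_{\beta_2}w_{\beta_3},
\]
respectively. Thus $\|T_{t'}\|\le Cw_\alpha\max_{i\ne j}w_{\beta_i}w_{\beta_j}$, and \eqref{tint} applies.
\end{proof}

\subsection{Conjugation of $\Nex$ and $\bH_0$}

\begin{lemma}\label{lem:apriori}
For $0\le s\le1$ we have $\langle\Nex\rangle_s\lesssim\eps$ and $\langle\bH_0\rangle_s^{1/2}\lesssim\eps+\delta$.
\end{lemma}

\begin{proof}
We have $[\Nex,S]=-4(\bB+\bB^*)$ and $[\bH_0,S]=-\bW_4-\bW_4^*$. By \eqref{tint} and Lemma~\ref{lem:fields},
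\[
|\langle\bB\rangle_s|\le g\langle\Nex\rangle_s^{1/2}\int_0^\infty w_2w_3w_4\,\dd t\lesssim\delta\langle\Nex\rangle_s^{1/2},\qquad
|\langle\bW_4\rangle_s|\le Cg\tn{c_1c_2}_s\lesssim\delta\langle\bH_0\rangle_s^{1/2}.
\]
So $\langle\Nex\rangle_s^{1/2}$ and $\langle\bH_0\rangle_s^{1/2}$ change by $\tO(\delta)$ on $[0,1]$. Finally, $\langle\Nex\rangle_0\le C\eps$.
\end{proof}

\begin{proposition}\label{prop:second}
$\langle\bH_0+\bW_0+\bW_4\rangle_1=\langle\bH_0\rangle_0+e_2+\tO\big(\delta^2(\eps+\eps^2)\big)$.
\end{proposition}

\begin{proof}
Let $\varphi(s)=\langle\bW_0+\bW_4\rangle_s$. Since $\partial_s\langle\bH_0\rangle_s=-\varphi(s)$, the left side equals
\[
\langle\bH_0\rangle_0+\int_0^1s\varphi'(s)\,\dd s,\qquad\text{where}\quad\varphi'(s)=-2\Re\langle[\bW_4,\bB^*]\rangle_s .
\]
By Wick's theorem, $[\bW_4,\bB^*]$ is the sum, over the non-empty sets $\Sigma$ of contracted species, of
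\[
\pm g^2\int_0^\infty\dd t\iint\dd x\,\dd y\,\prod_{\alpha\in\Sigma}C_\alpha^t(x-y)\,\Big(\prod_{\beta\notin\Sigma}c_\beta^t(y)\Big)^*\prod_{\beta\notin\Sigma}c_\beta(x).
\]
The term with $|\Sigma|=4$ is the constant $-\ell^2e_2$. We bound the expectations of the others using \eqref{tint}, \eqref{contr} and Lemmas~\ref{lem:fields} and~\ref{lem:apriori}.

If $|\Sigma|=3$, one of the contractions belongs to a hole and is bounded. The kernel thus has $L^1$-norm at most $Cw_\alpha w_{\alpha'}$, and the term is $\tO(\delta^2\eps)$.

If $|\Sigma|=2$, the kernel has $L^1$-norm at most $w_\alpha w_{\alpha'}$, and the term is $\tO(\delta^2(\eps+\delta)^2)$.

If $|\Sigma|=1$, the convolution has norm at most one. The product of three fields at $x$ contains a hole, so its $\tn\cdot_s$-norm is $\tO(\eps+\delta)$. The product at $y$ has $\tn\cdot_s$-norm $\tO(w_\beta w_{\beta'}\eps^{1/2})$. The term is therefore $\tO(\delta^2(\eps+\delta)\eps^{1/2})$.

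All three bounds are $\tO(\delta^2(\eps+\eps^2))$.
\end{proof}

\subsection{Conjugation of a pair of annihilation operators}

Let $X(x)=c_\alpha(x)c_\beta(x)$ with $\alpha\ne\beta$, and let $\alpha',\beta'$ be the other two species. Denote by $M_X$ the term with two contractions in $[X,\bB^*]$:
\begin{equation}\label{M}
M_X(x)=\pm g\int_0^\infty\dd t\int\dd y\,(C_\alpha^tC_\beta^t)(x-y)\,c^t_{\alpha'}(y)^*c^t_{\beta'}(y)^* .
\end{equation}
Note that $M_X(x)\Omega=X(x)\bB^*\Omega$.

\begin{lemma}\label{lem:pair}
We have $\|M_X(x)\|\lesssim\delta$ and $\tn{X+M_X}_1\lesssim\eps$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{tint} and \eqref{contr}. For the second,
\[
\partial_s\Big(\ee^{-sS}(X+sM_X)\ee^{sS}\Big)=\ee^{-sS}\Big(M_X-[X,\bB^*]+s[M_X,\bB]\Big)\ee^{sS}.
\]
Up to signs, $M_X-[X,\bB^*]$ is the sum of $[c_\alpha,\bB^*]c_\beta$ and $[c_\beta,\bB^*]c_\alpha$. By Lemmas~\ref{lem:fields} and~\ref{lem:apriori}, its $\tn\cdot_s$-norm is $\tO(\delta\eps^{1/2})$. The Leibniz rule and the last bound of Lemma~\ref{lem:fields} give
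\[
\|[M_X(x),\bB]\|\lesssim\delta^2\int_0^\infty w_\alpha w_\beta(w_{\alpha'}+w_{\beta'})\,\dd t\lesssim\delta^2 .
\]
Apply the derivative to $\psi_0$ and integrate over $s$. Since $\tn X_0\lesssim\eps$, this yields $\tn{X+M_X}_1\lesssim\eps+\delta\eps^{1/2}+\delta^2\lesssim\eps$.
\end{proof}

\subsection{Conjugation of $\bW_1$, $\bW_2$ and $\bW_3$}

\begin{proposition}\label{prop:third}
$\langle\bW_1+\bW_2+\bW_3\rangle_1=e_3+\tO\big(\delta(\eps^{3/2}+\eps^2)\big)$.
\end{proposition}

\begin{proof}
Each term of $\bW_2$ has the form $\pm g\int X'(x)^*X(x)\,\dd x$, with pairs $X,X'$ as in Lemma~\ref{lem:pair}. By that lemma, we may replace $X'^*X$ by $M_{X'}^*M_X$ with an error $\tO(\delta(\delta\eps+\eps^2))$.

Now normal order $M_{X'}^*M_X$. The constant term is $\langle X'\bB^*\Omega,X\bB^*\Omega\rangle$, and these constants add up to $e_3$. Every other term has a creation operator on the far left and an annihilation operator on the far right. These two cost a factor $\langle\Nex\rangle_1$. Bound the kernels in \eqref{M} in $L^1$, the remaining fields in operator norm, and a possible contraction in $L^\infty$. By \eqref{contr}, each of the two $t$-integrals then contains three distinct factors $w_\alpha$. So these terms contribute $\tO(\delta^3\eps)$.

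Call $1,3$ partners, and likewise $2,4$. Each term of $\bW_3$ consists of one creation operator $c_\alpha^*$ and the annihilation operators of all species except the partner $\bar\alpha$ of $\alpha$. One of these, say $c_\beta$, belongs to a hole and has norm at most $C$. The term is thus $\pm g\int c_\alpha^*c_\beta X$, and
\[
c_\alpha^*c_\beta X=c_\alpha^*c_\beta(X+M_X)-c_\alpha^*M_Xc_\beta-c_\alpha^*[c_\beta,M_X].
\]
The first two summands contribute $\tO(\delta\eps^{3/2})$ and $\tO(\delta^2\eps)$. The operator $M_X$ creates the species $\beta$ and $\bar\alpha$, so $[c_\beta,M_X]$ is a convolution of $c_{\bar\alpha}^*$. But $\int c_\alpha(x)^*c_{\bar\alpha}(x+y)^*\,\dd x=0$ for all $y$, because particles and holes of the same spin occupy disjoint modes. Hence the last summand integrates to zero. Finally, $\bW_1=\bW_3^*$.
\end{proof}

\subsection{Conclusion of Theorem~\ref{thm:soft}}

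Put $Z=\langle\bH_0\rangle_0$. By \eqref{wick}, Lemma~\ref{lem:apriori} and Propositions~\ref{prop:second} and~\ref{prop:third}, every normalized $\psi$ satisfies
\[
\big|\langle\cH-\mu\cdot\cN\rangle_1-(e_1+e_2+e_3-\mu\cdot n)-Z\big|\lesssim\delta Z^{3/4}+\delta Z+\delta^4 .
\]
By Young's inequality, the left side is at most $Z/2+\tO(\delta^4)$. Since $Z\ge0$, this proves the lower bound on the spectrum.

For $\psi=\ee^S\Omega$ we have $Z=0$. As $S$ commutes with $\cN_\up$ and $\cN_\dn$, this gives the particle numbers and the energy of $\psi$, and hence the upper bound.

To check \eqref{pairdens}, expand $a_{\sigma'}(x)a_\sigma(x+z)$ and move the bounded hole creation operators to the left. The resulting terms have $\tn\cdot_1$-norms $O(1)$, $O(\langle\Nex\rangle_1^{1/2})$ or $\tO(\langle\bH_0\rangle_1^{1/2})$. The last two are $\tO(\delta)$ by Lemma~\ref{lem:apriori}.\qed

\section{Step 4. Evaluation of the coefficients}\label{s4}

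\subsection{Removal of the cutoffs}

\begin{proposition}\label{prop:eval}
The integrals $Y_j$ are bounded uniformly in the polarization. For both choices in \eqref{pm}, with $g_0=8\pi\delta_0$,
\[
e_1+e_2+e_3=2\pi(\varrho_\up^2+\varrho_\dn^2)+g_0\varrho_\up\varrho_\dn-g_0^2\int_{B_\up\times B_\dn}I\,\db k\,\db k'+g_0^3(Y_1+Y_2-Y_3-Y_4)+\tO(\delta^4).
\]
\end{proposition}

\begin{proof}
Write $\sum'$ for a sum with a factor $\ell^{-2}$ for each momentum; $k$ and $k'$ always range over the Fermi balls. Let $\cD_\eta$ be $\cD$ with $k_\sigma$ replaced by $\bar k_\sigma$, with $D$ replaced by $D+4\eta$, and restricted to $|p|,|p'|\le\Lambda$. Up to a negligible error,
\[
e_1=2\pi(\varrho_\up^2+\varrho_\dn^2)+g\,{\sum_{k,k'}}'1 .
\]
The vector $\bB^*\Omega$ contains one excitation of each species, with amplitude $g\ell^{-2}v\cD_\eta$. Thus $e_2=-g^2\sum'v^2\cD_\eta$.

Only the terms of $\bW_2$ that preserve the species contribute to $e_3$. They scatter the pairs $\{1,2\}$ and $\{3,4\}$ with sign $+$, and the pairs $\{2,3\}$ and $\{1,4\}$ with sign $-$. Hence $e_3=g^3(\tilde Y_1+\tilde Y_2-\tilde Y_3-\tilde Y_4)$, where $\tilde Y_j$ arises from $Y_j$ as follows. Omit the subtraction in $I$, write the square as a double integral, replace integrals by $\sum'$ and $\cD$ by $v\cD_\eta$, and insert one more factor $v$ for the scattered pair.

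\emph{Large momenta in $\tilde Y_2,\tilde Y_3,\tilde Y_4$.} In these sums, and in $Y_2,Y_3,Y_4$, we may restrict the outer variable $p$ (or $p'$, for $j=4$) to modulus at most $K$. The error is $O(K^{-2})$: beyond $K$ both denominators are at least $c|p|^2$, and the other three free momenta can be taken to be holes. After this restriction, all factors $v$ equal $1+O(bK)$ and may be replaced by $1$.

\emph{Large momenta in $e_2$ and $\tilde Y_1$.} Put $\Phi_z(k,k')=\sum_p'\ee^{\ii z\cdot(p-k)}v\cD_\eta$. Then
\[
e_2=-g^2{\sum_{k,k'}}'\hat m(k+k')\int\Phi_z\,\nu(\dd z),\qquad\tilde Y_1={\sum_{k,k'}}'\hat m(k+k')\int|\Phi_z|^2\,\nu(\dd z),
\]
and $\hat m(k+k')=1+O(b^2)$. Let $z$ be in the support of $\nu$. For $|p|\le K$ we have $\ee^{\ii z\cdot(p-k)}v=1+O(bK)$, and $\sum'_p\cD_\eta\lesssim1$ by \eqref{dos}. For $K<|p|\le\Lambda$, the summand is
\[
\ee^{\ii z\cdot p}\frac{\hat\nu(p)}{2p^2}+O\big(|p|^{-3}+b|p|^{-2}\big),
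\]
except on a shell of width $O(1)$ at $|p|=\Lambda$, which contributes $O(1/\Lambda)$. Replacing the sum of the main term by an integral costs $O(1/\ell)$. The angular mean of $\ee^{\ii z\cdot p}$ is $\hat\nu(p)$. Therefore $\Phi_z=I_K+\lambda+O(1/K)$, with
\[
I_K={\sum_{|p|\le K}}'\cD_\eta-\frac1{4\pi}\ln\frac K\kappa,\qquad\lambda=\frac1{4\pi}\ln\frac K\kappa+\frac1{4\pi}\int_K^\Lambda\hat\nu(p)^2\,\frac{\dd p}p .
\]
Both $I_K$ and $\lambda$ are $\tO(1)$. By \eqref{bessel} and $\kappa=2\ee^{-\gamma}$, both choices in \eqref{pm} satisfy
\[
\frac1g+\lambda=\frac1{g_0}+O(1/K).
\]
Expanding $(g^{-1}+\lambda+I_K)^{-1}$ in two ways, we find
\[
g-g^2(I_K+\lambda)+g^3(I_K+\lambda)^2=g_0-g_0^2I_K+g_0^3I_K^2+\tO(\delta^4).
\]
In front of $\tilde Y_2,\tilde Y_3,\tilde Y_4$ we use $g^3=g_0^3+\tO(\delta^4)$; these sums are $O(1)$ by the two remaining steps.

\emph{From sums to integrals.} All momenta are now $O(K)$. The summands are built from indicator functions of discs and from at most two factors $(|D|+4\eta)^{-1}$, which are bounded and Lipschitz with constants $(K/\eta)^C$. We may thus replace the sums by integrals, and $\bar k_\sigma$ by $k_\sigma$, with the negligible error $(K/\eta)^C\ell^{-1/3}$.

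\emph{Removal of $\eta$.} Let $\beta_\eta$ be any of the inner integrals of $\cD_\eta$, as a function of the two outer momenta. On the support of $\cD$, the denominator $D$ is the sum of the four excitation energies $|q^2-k_\sigma^2|$. Hence $D\ge E+E'$, where $E$ is the energy of the inner momentum and $E'$ that of one outer momentum. The image of $\db q$ under $q\mapsto|q^2-k_\sigma^2|$ is at most $\dd E/(2\pi)$. Therefore
\[
\beta_0\le C\ln(2+K^2/E'),\qquad0\le\beta_0-\beta_\eta\le C\ln(1+4\eta/E').
\]
It follows that $\|\beta_0\|_2^2\le CK^4$ and $\|\beta_0-\beta_\eta\|_2^2\le CK^2\eta$. Setting $\eta=0$ thus causes a negligible error. After this, $I_K$ has become $I+O(1/K)$, because $\cD=1/(2p^2)+O(|p|^{-3})$ for large $p$. This proves the formula.

The same bounds on $\beta_0$ and on the large momenta, with a fixed constant in place of $K$, show that $Y_j\le C$.
\end{proof}

\subsection{The functions $F$ and $G$}

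We use the Stieltjes transform of the semicircle law,
\begin{equation}\label{semi}
\int_{|k|\le A}\frac{\dd k}{z-k_1}=2\pi\big(z-\sqrt{z^2-A^2}\big),\qquad z\in\mathbb C\setminus[-A,A].
\end{equation}
It is bounded by $2\pi A$, and its real part tends to $2\pi x$ as $z\to x\in(-A,A)$.

\begin{lemma}\label{lem:F}
With $F$ as in \eqref{F}, $\displaystyle\int_{B_\up\times B_\dn}I\,\db k\,\db k'=-\frac{\varrho_\up\varrho_\dn}{4\pi}F(t)$.
\end{lemma}

\begin{proof}
We may assume $k_\up\ge k_\dn>0$. Put $q=(p-p')/2$ and $r=(k-k')/2$, so that
\[
D=2(q^2-r^2)=2(p-k)\cdot(p-k').
\]
Then $I$ is the limit of $\int_{|q|\le Q}\cD\,\db q-(4\pi)^{-1}\ln(Q/\kappa)$ as $Q\to\infty$, uniformly in $k,k'$. For fixed large $Q$, replace $1/D$ by $\Re(D+\ii\epsilon)^{-1}$. The limit $\epsilon\to0$ recovers $\cD$ by monotone convergence. Write
\[
\one(p\notin B_\up,\,p'\notin B_\dn)=1-\one(p\in B_\up)-\one(p'\in B_\dn)+\one(p\in B_\up,\,p'\in B_\dn).
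\]
The last term integrates to zero, since $D$ is odd under $(k,k')\leftrightarrow(p,p')$.

For the first term, the $q$-integral tends to $(4\pi)^{-1}\ln(Q/|r|)+O(Q^{-2})$. By Newton's theorem, the mean of $\ln|r|$ over $B_\up\times B_\dn$ is $\ln(k_\up/2)-\frac12+\frac t4$.

For the second term, integrate first over $k\in B_\up$ using \eqref{semi}. By dominated convergence and Newton's theorem, the limit is $-(2\pi)^{-6}$ times
\[
\pi\int_{B_\up}\dd p\int_{B_\dn}\dd k'\,\frac{p\cdot(p-k')}{|p-k'|^2}=\pi^2\int_{B_\up}\min\{p^2,k_\dn^2\}\,\dd p=\pi^3\Big(k_\up^2k_\dn^2-\frac{k_\dn^4}2\Big).
\]
In the same way, the third term gives $-(2\pi)^{-6}\pi^3k_\dn^4/2$. Together these two equal $-\varrho_\up\varrho_\dn/(4\pi)$.

The mean of $-4\pi I$ is therefore $\ln(k_\up/2\kappa)+\frac12+\frac t4$. Since $k_\up^2=4\pi/(1+t)$, this is $F(t)$.
\end{proof}

\begin{lemma}\label{lem:G}
$G(1)>0$.
\end{lemma}

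\begin{proof}
We have $Y_2\ge0$. By Lemma~\ref{lem:F} and Jensen's inequality, $Y_1\ge\varrho_\up\varrho_\dn F(1)^2/(16\pi^2)$, where $F(1)>0.85$. It thus suffices to show that
\begin{equation}\label{ring}
Y_3=Y_4=\frac{2\ln2-1}{32\pi^2}\,\varrho_\up\varrho_\dn,
\end{equation}
because $2\ln2-1<0.39<0.85^2$. These are the ring diagrams computed in \cite{Kai2}; we include the short calculation.

Let $k_F=k_\up=k_\dn$. Let $\sigma_u$ be the image of $\one(|k|\le k_F<|k+u|)\,\db k$ under $k\mapsto E=|k+u|^2-k^2$, and let $\chi(u,\omega)=\int2E(E^2+\omega^2)^{-1}\sigma_u(\dd E)$. Then
\[
Y_3=\int\db u\iiint\frac{\sigma_u(\dd E)\,\sigma_u(\dd E')\,\sigma_u(\dd E'')}{(E+E')(E+E'')}=\frac16\int\db u\int_{\mathbb R}\frac{\dd\omega}{2\pi}\,\chi(u,\omega)^3 .
\]
The constraint $|k+u|>k_F$ may be dropped in $\chi$, by antisymmetry under $k\mapsto-k-u$. Substitute $(u^2+\ii\omega)/(2|u|)=k_F\cosh(\xi+\ii\vartheta)$, with $\xi>0$ and $|\vartheta|<\pi/2$. Then \eqref{semi} gives $\chi=(1-\tanh\xi)/(4\pi)$, and the measure becomes
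\[
4\pi^{-2}k_F^4\cosh^2\xi\,\cos^2\vartheta\,(\sinh^2\xi+\sin^2\vartheta)\,\dd\xi\,\dd\vartheta .
\]
With $T=\tanh\xi$ we obtain
\[
Y_3=\frac{k_F^4}{12\pi(4\pi)^3}\int_0^1\frac{1+3T^2}{(1+T)^3}\,\dd T=\frac{k_F^4\,(2\ln2-1)}{8\pi(4\pi)^3},
\]
which is \eqref{ring}.
\end{proof}

\section{Step 5. Conclusion of Theorem~\ref{main}}\label{s5}

Let $e_*$ be the sum of the four explicit terms in \eqref{maineq}, with $\delta_0$ in place of $\delta$. By Proposition~\ref{prop:eval} and Lemma~\ref{lem:F}, we have $e_1+e_2+e_3=e_*+\tO(\delta^4)$ for both $\cH^+$ and $\cH^-$.

For the lower bound, take $\mu$ as in Section~\ref{s3} and combine \eqref{boxlow}, Proposition~\ref{prop:low} and Theorem~\ref{thm:soft} for $\cH^-$. Since $n_\sigma-\varrho_\sigma=O(\ell^{-1/3})$, this gives
\[
e(\varrho_\up,\varrho_\dn)\ge e_*-C\delta^4|\ln\delta|^C .
\]
For the upper bound, apply Proposition~\ref{prop:up} to the state $\ee^S\Omega$ of Theorem~\ref{thm:soft} for $\cH^+$, and then use \eqref{boxup}. This gives
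\[
e(\varrho_\up,\varrho_\dn)\le e_*+C\delta^4|\ln\delta|^C+C\|V_1\|_1 .
\]
By Lemma~\ref{lem:tail}, the term $\|V_1\|_1$ and the replacement of $\delta_0$ by $\delta$ each cost at most $C\delta^2\tau$. The assertions about $G$ are contained in Proposition~\ref{prop:eval} and Lemma~\ref{lem:G}. Scaling back to general $\varrho$ completes the proof.\qed

\end{document}
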